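\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\curl}{\nabla\times}
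\renewcommand{\div}{\mathrm{div}\,}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

\title[Uniqueness and symmetry of divergence-free ground states]{Uniqueness and cylindrical symmetry of divergence-free ground states: sharp Sobolev inequalities and related normalized curl-curl problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the sharp Sobolev inequality for divergence-free fields
\[
\int_{\R^3}|\curl\UU|^2\,dx\ge S_0\Big(\int_{\R^3}|\UU|^6\,dx\Big)^{1/3},\qquad \div\UU=0,
\]
has exactly one extremal up to multiples and similarities. It is nondegenerate, cylindrically symmetric, and has no azimuthal component. The same holds for the Korn--Sobolev inequality, for the energy of every isotropic elastic material, and for polyharmonic versions of any order $m$ in dimension $2m+1$. For general convex zero-mass nonlinearities, all solutions of Morse index one are cylindrically symmetric. For the curl-curl problem with prescribed $L^2$-norm, posed on all divergence-free fields, we show that azimuthal solutions are never ground states in the mass supercritical range, and that the ground state is unique near the Sobolev exponent. The main tool is a bound, independent of the potential, for the kernel of the linearized operator.
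\end{abstract}

\maketitle

\section{Introduction}

This paper is about the shape and the number of least energy solutions $\UU\colon\R^3\to\R^3$ to the two problems
\begin{align}
\label{eq:zero}
&\curl\curl\UU+\nabla\Pi=f(\UU),\qquad \div\UU=0,\\
\label{eq:norm}
&\curl\curl\UU+\lambda\UU+\nabla\Pi=|\UU|^{p-2}\UU,\qquad \div\UU=0,\qquad \int_{\R^3}|\UU|^2\,dx=\rho,
\end{align}
and to their polyharmonic analogues. The mass $\rho>0$ is given, while the function $\Pi$ and the number $\lambda$ are Lagrange multipliers. One may regard $\UU$ as a vector potential varied within the Coulomb gauge, or as the velocity in a nonlinear Stokes system with pressure $\Pi$. For $f(\UU)=|\UU|^4\UU$, \eqref{eq:zero} is the Euler--Lagrange equation of the sharp inequality
\begin{equation}\label{eq:sob3}
\int_{\R^3}|\nabla\UU|^2\,dx=\int_{\R^3}|\curl\UU|^2\,dx\ge S_0\Big(\int_{\R^3}|\UU|^6\,dx\Big)^{1/3},\qquad\div\UU=0.
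\end{equation}

Curl-curl problems are often treated by means of the \emph{azimuthal} ansatz
\begin{equation}\label{eq:azim}
\UU(x)=\frac{u(r,x_3)}{r}\,(-x_2,x_1,0),\qquad r=\sqrt{x_1^2+x_2^2}.
\end{equation}
Then both $\UU$ and the nonlinear term are divergence-free, $\nabla\Pi=0$, and $u$ solves a scalar equation with the singular potential $r^{-2}$. In this way Bieganowski, Mederski, and Schino \cite[Theorem 5.3]{BMS} obtained the first normalized solutions to a curl-curl problem, in particular solutions to \eqref{eq:norm} for $10/3<p<6$. These have least energy among the fields \eqref{eq:azim}. It is natural to ask what happens when no symmetry is imposed. Are the ground states cylindrically symmetric? Are they azimuthal? Are they unique?

For the scalar Sobolev inequality, symmetry and uniqueness go back to Aubin \cite{Aubin} and Talenti \cite{Talenti}. Their methods do not apply to \eqref{eq:sob3}, since rearrangements destroy the constraint. The same is true of the reflection method of Lopes \cite{Lopes} and Mari\c{s} \cite{Maris}. Moreover, there is no maximum principle, no conformal invariance, and no radial divergence-free field, so even a symmetric solution does not satisfy an ordinary differential equation.

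Sharp results under the divergence constraint are available for some \emph{quadratic} inequalities, where variables can be separated; see Costin and Maz'ya \cite{CM} for the Hardy--Leray inequality and Hamamoto \cite{Hamamoto} for the uncertainty principle. Nonquadratic inequalities for the curl have been studied mainly in gauge-invariant form, with the norm of $\UU$ minimized over all $\UU+\nabla\varphi$. There, extremals exist by Mederski and Szulkin \cite{MSz} and Frank and Loss \cite{FLoss}, and Mederski \cite{Med} has classified them, at the conformal exponent, within two symmetry classes. Wang and Zhang \cite{WZ} have found the extremals of a conformally invariant inequality for the helicity. Ground states of vector Schr\"odinger equations with a Lam\'e-type operator were constructed by Colin and Weinstein \cite{CW}. We know of no earlier result on the symmetry or the uniqueness of extremals for \eqref{eq:sob3}.

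We show that the extremal for \eqref{eq:sob3} is unique up to multiples and similarities, that it is nondegenerate, and that in suitable coordinates it is \emph{poloidal}:
\begin{equation}\label{eq:pol}
\UU(x)=\frac{u(r,x_3)}{r}\,(x_1,x_2,0)+w(r,x_3)\,(0,0,1),\qquad u\text{ odd and }w\text{ even in }x_3.
\end{equation}
In fact, we classify all solutions of Morse index one (Theorem \ref{th:main}), and we do so for the whole family of energies
\begin{equation}\label{eq:family}
\int_{\R^3}|\curl\UU|^2+\frac1\theta(\div\UU)^2\,dx,\qquad 0\le\theta\le2,
\end{equation}
where $\theta=0$ stands for the constraint $\div\UU=0$. The values $\theta=1/2$ and $\theta=3/4$ give twice the squared $L^2$-norm of the symmetric gradient and of its trace-free part. Thus the two sharp Korn--Sobolev inequalities are covered, and so is every isotropic elastic material ($0<\theta<3/4$). Cylindrical symmetry holds for a general class of nonlinearities (Theorem \ref{th:general}). For \eqref{eq:norm}, we prove that ground states are not azimuthal for any $p\in(10/3,6)$, and that they are unique and of the form \eqref{eq:pol} when $p$ is close to $6$ (Theorem \ref{th:norm}).

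The argument rests on one observation. If $K_\theta$ is the fundamental solution associated with \eqref{eq:family}, then $|x|^2K_\theta(x)$ is conditionally negative definite (Proposition \ref{prop:identity}). We deduce that, at a solution of Morse index one, an element of the kernel of the linearized operator is determined by six moments (Proposition \ref{prop:kernel}). The group of similarities of $\R^3$ has dimension seven, so one of its generators must annihilate the solution. This is the cylindrical symmetry. The other six generators fill the kernel, which is the nondegeneracy. Uniqueness follows by continuation to $\theta=1$, where the problem becomes scalar.

Several ingredients are borrowed. Testing a second variation with coordinate functions after centring is the idea of Hersch \cite{Hersch}, in the form used by Frank and Lieb \cite{FLieb}; here it is applied to the kernel rather than to the solution. The conditional negativity of $|x|$ is due to Schoenberg \cite{Schoenberg}. Klartag \cite{Klartag} showed, by a different method, that first Neumann eigenfunctions of convex bodies are determined by finitely many moments. Continuation of solutions of index one is the scheme of Frank and Lenzmann \cite{FLenz}.

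We also state what is not proved. We have no closed formula for $S_0$. The uniqueness range for \eqref{eq:norm} is not explicit, so uniqueness for the Kerr exponent $p=4$ remains open. Finally, our extremal has $\nabla\Pi\ne0$ (Remark \ref{rem:pressure}), so we do not settle the symmetry question for the gauge-invariant inequality of \cite{MSz}.

Section \ref{sec:setting} contains the functional setting and the bound for the kernel. The results on \eqref{eq:zero} are stated in Section \ref{sec:main} and proved in Section \ref{sec:proof}. Section \ref{sec:norm} deals with \eqref{eq:norm}.

\section{Functional setting}\label{sec:setting}

Throughout, $m\ge1$ is an integer and
\[
N:=2m+1,\qquad q:=\frac{2N}{N-2m}=2N,\qquad s:=\frac{q}{q-2}=\frac{N}{N-1}.
\]
The Introduction corresponds to $m=1$. Fields take values in $\R^N$, integrals are over $\R^N$, $|\cdot|_r$ is the $L^r$-norm, $\jx:=1+|x|$, and $\widehat v(\xi):=\int e^{-ix\cdot\xi}v\,dx$. We write $|\nabla^k\UU|_2:=|(-\Delta)^{k/2}\UU|_2$, and $\cD^{m,2}\subset L^q$ is the completion of $\cC_0^\infty(\R^N,\R^N)$ in the norm $|\nabla^m\cdot|_2$.

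For $\theta\in(0,2]$, let $\cH_\theta$ be the space $\cD^{m,2}$ with the norm
\[
[\UU]_\theta^2:=|\nabla^m\UU|_2^2+\Big(\frac1\theta-1\Big)|\nabla^{m-1}\div\UU|_2^2 .
\]
Let $\cH_0:=\{\UU\in\cD^{m,2}:\div\UU=0\}$ with $[\UU]_0:=|\nabla^m\UU|_2$. The scalar products are denoted by $(\cdot,\cdot)_\theta$. In all cases $|\nabla^m\UU|_2^2\le2[\UU]_\theta^2$, hence
\[
S_\theta:=\inf_{\UU\in\cH_\theta\setminus\{0\}}\frac{[\UU]_\theta^2}{|\UU|_q^2}\ge\frac{S_1}{2}>0 .
\]
The group $\cG$ of similarities acts isometrically on $\cH_\theta$ and on $L^q$ by
\begin{equation}\label{eq:action}
g\UU(x):=t^{-1/2}R\,\UU\big(t^{-1}R^{-1}(x-y)\big),\qquad t>0,\quad R\in\cO(N),\quad y\in\R^N.
\end{equation}

Put $P^\perp(\xi):=\xi\otimes\xi/|\xi|^2$ and $P:=I-P^\perp$, and define matrix-valued kernels by
\[
\widehat K_\theta:=|\xi|^{-2m}(P+\theta P^\perp),\qquad \widehat G_\lambda:=(|\xi|^{2m}+\lambda)^{-1}P\quad(\lambda>0).
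\]
The kernel $K_\theta$ is even, symmetric, and homogeneous of degree $-1$. The operator $\cK_\theta v:=K_\theta*v$ is affine in $\theta$ and maps $L^{q'}$ onto a dense subspace of $\cH_\theta$, with
\begin{equation}\label{eq:riesz}
(\cK_\theta v,a)_\theta=\int v\cdot a\,dx\qquad\text{for all }a\in\cH_\theta .
\end{equation}
We also use the Banach spaces
\[
Y_k:=\{v:\jx^k|v|\in L^\infty\},\qquad X:=\{\UU\in\cC^1:\UU\in Y_1,\ \nabla\UU\in Y_2\}.
\]

\begin{Lem}\label{lem:kernels}
Let $k$ be one of the kernels $K_\theta$, $\theta\in[0,2]$, or $G_\lambda$, $\lambda>0$. Then
\[
|k(x)|+|x||\nabla k(x)|\lesssim|x|^{-1},
\]
and convolution with $k$ is bounded from $Y_{N+1}$ to $X$, uniformly in $\theta$ and $\lambda$. Moreover, $G_\lambda(x)\to K_0(x)$ as $\lambda\to0^+$ for every $x\ne0$.
\end{Lem}

\begin{proof}
We have $|\partial^\alpha\widehat k|\le C_\alpha|\xi|^{-2m-|\alpha|}$ uniformly. Hence the piece $k_j$ of $k$ with frequencies $|\xi|\sim2^j$ satisfies $|\nabla^lk_j(x)|\lesssim2^{j(1+l)}(1+2^j|x|)^{-3}$ for $l=0,1$. Summing over $j\in\mathbb Z$ gives the bounds and, by dominated convergence, the limit. Finally, $\int|x-y|^{-l}\langle y\rangle^{-N-1}dy\lesssim\jx^{-l}$ for $l=1,2$.
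\end{proof}

The next lemma, a form of the regularity lifting used in \cite{CLO}, provides all the decay estimates that we need.

\begin{Lem}\label{lem:decay}
Let $\mathcal P$ be a relatively compact set of nonnegative functions in $L^s(\R^N)$. Suppose that $V\in\mathcal P$, $0\le w\in L^q$, and $w\le|x|^{-1}*(Vw)$.
\begin{enumerate}
\item[(a)] For $N<r<\infty$ there holds $|w|_r\le C(\mathcal P,r)|w|_q$.
\item[(b)] If $\mathcal P$ is also bounded in $L^1\cap L^2$, then $w\le C(\mathcal P)|w|_q\jx^{-1}$.
\end{enumerate}
\end{Lem}

\begin{proof}
We may assume $|w|_q=1$.

(a) Write $V=V'+V''$ with $V'':=V\mathbf 1_{\{V\le M,\,|x|\le M\}}$. By compactness, $|V'|_s\to0$ as $M\to\infty$, uniformly on $\mathcal P$. By the H\"older and Hardy--Littlewood--Sobolev inequalities, we can fix $M$ such that $Bu:=|x|^{-1}*(V'u)$ has norm at most $1/2$ on both $L^q$ and $L^r$. Since $|x|^{-1}*(V''w)\le C\jx^{-1}$, we have $w\le Bw+C\jx^{-1}$. Iterating, and using $B^jw\to0$ in $L^q$, we get $w\le C\sum_{j\ge0}B^j\jx^{-1}$. The series is bounded in $L^r$.

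(b) Fix $1<t_1<s<t_2<2$. Then
\begin{equation}\label{eq:Linf}
\big||x|^{-1}*u\big|_\infty\lesssim|u|_{t_1}+|u|_{t_2}.
\end{equation}
By (a) and H\"older's inequality, $Vw$ is bounded in $L^1\cap L^{t_2}$, so $|w|_\infty\le C$. By interpolation, $V\mathbf 1_{\{|x|\ge M\}}\to0$ in $L^{t_1}\cap L^{t_2}$ as $M\to\infty$, uniformly on $\mathcal P$. Let $\omega(M):=\operatorname{ess\,sup}_{|x|\ge M}w$. Splitting the convolution at $|y|=M$ and using \eqref{eq:Linf}, we find
\[
\omega(2M)\le M^{-1}|Vw|_1+\tfrac14\omega(M)\qquad\text{for }M\ge M_0(\mathcal P).
\]
Hence $M\omega(M)$ is bounded.
\end{proof}

We recall the following consequence of G\'erard's profile decomposition \cite{Gerard}: if $(\UU_n)$ is bounded in $\cD^{m,2}$ and $\liminf_n|\UU_n|_q>0$, then, along a subsequence,
\begin{equation}\label{eq:gerard}
g_n\UU_n\weakto\UU\ne0\ \text{ in }\cD^{m,2}\text{ and a.e., for some }g_n\in\cG\text{ with }R=I.
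\end{equation}

\begin{Lem}\label{lem:exist}
If $\UU_n\in\cH_\theta$, $|\UU_n|_q=1$, and $[\UU_n]_\theta^2\to S_\theta$, then $g_n\UU_n$ converges in $\cH_\theta$ along a subsequence, for some $g_n\in\cG$. In particular, $S_\theta$ is attained.
\end{Lem}

\begin{proof}
Take $g_n$ and $\UU$ from \eqref{eq:gerard} and let $t:=|\UU|_q^q\in(0,1]$. By the Brezis--Lieb lemma,
\[
S_\theta=[\UU]_\theta^2+\lim_n[g_n\UU_n-\UU]_\theta^2\ge S_\theta\big(t^{2/q}+(1-t)^{2/q}\big).
\]
Thus $t=1$, $[\UU]^2_\theta\ge S_\theta$, and the convergence is strong.
\end{proof}

\subsection{The second-moment identity}

\begin{Prop}\label{prop:identity}
If $v\in Y_{N+2}$ and $\int v\,dx=0$, then
\begin{multline}\label{eq:identity}
\frac12\iint|x-y|^2\,v(x)\cdot K_\theta(x-y)v(y)\,dx\,dy\\
=-\frac1{(2\pi)^N}\int\frac{(m-1+\theta)|P\widehat v|^2+m(2-\theta)|P^\perp\widehat v|^2}{|\xi|^{N+1}}\,d\xi .
\end{multline}
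In particular, the left-hand side is nonpositive for $\theta\in[0,2]$.
\end{Prop}

\begin{proof}
Since $N=2m+1$, for $\xi\ne0$ we have
\[
\Delta|\xi|^{-2m}=2m|\xi|^{-N-1},\qquad \Delta P^\perp=|\xi|^{-2}(2I-2NP^\perp)=|\xi|^{-2}(2P-4mP^\perp).
\]
Write $\widehat K_\theta=|\xi|^{-2m}(I+(\theta-1)P^\perp)$. The first factor is radial and the second is homogeneous of degree zero, so their gradients are orthogonal. Therefore
\[
M(\xi):=\Delta\widehat K_\theta(\xi)=2|\xi|^{-N-1}\big((m-1+\theta)P+m(2-\theta)P^\perp\big),\qquad\xi\ne0 .
\]
We claim that
\begin{equation}\label{eq:levy}
|x|^2K_\theta(x)=\frac1{(2\pi)^N}\int\big(1-\cos(x\cdot\xi)\big)M(\xi)\,d\xi .
\end{equation}
The integral converges absolutely. Both sides are even and homogeneous of degree $1$, and their Fourier transforms equal $-M$ away from the origin. Their difference is thus an even polynomial, homogeneous of degree $1$, and so it vanishes.

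Insert \eqref{eq:levy} into the left-hand side of \eqref{eq:identity}. Fubini's theorem applies because $\jx v\in L^1$, and $\widehat v(0)=0$ gives the result.
\end{proof}

Now let $W$ be a continuous field of symmetric matrices such that
\begin{equation}\label{eq:W}
|W|\lesssim\jx^{-N-1},\quad\text{and each }W(x)\text{ is either positive definite or zero.}
\end{equation}
Since $|W|\in L^s$, the map $\cA\colon\cH_\theta\to L^2$, $\cA a:=W^{1/2}a$, is compact. By \eqref{eq:riesz}, $\cA^*=\cK_\theta W^{1/2}$. Hence
\[
\cA^*\cA=\cK_\theta W\ \text{ on }\cH_\theta\qquad\text{and}\qquad T:=\cA\cA^*=W^{1/2}\cK_\theta W^{1/2}\ \text{ on }L^2
\]
are compact nonnegative operators with the same positive eigenvalues, multiplicities included. By Lemmas \ref{lem:kernels} and \ref{lem:decay}, the corresponding eigenfunctions of $\cK_\theta W$ belong to $X$. We set
\[
L(a):=[a]_\theta^2-\int Wa\cdot a\,dx,\qquad \cN:=\{a\in\cH_\theta:a=\cK_\theta(Wa)\}.
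\]
The Morse index of the quadratic form $L$ is the number of eigenvalues of $\cK_\theta W$ greater than $1$, and $\cN$ is its kernel.

\begin{Prop}\label{prop:kernel}
Let $\theta\in[0,2]$ and assume \eqref{eq:W}. Let $\psi$ be an eigenfunction of $\cK_\theta W$ with positive eigenvalue, and suppose that $L\ge0$ on the orthogonal complement of $\psi$ in $\cH_\theta$. Then the map
\[
\Lambda\colon\cN\to\R^N\times\R^N,\qquad \Lambda a:=\Big(\int Wa\,dx,\ \int x\,(\psi\cdot Wa)\,dx\Big),
\]
is injective. In particular, $\dim\cN\le2N$.
\end{Prop}

\begin{proof}
Let $h\in L^2$ be orthogonal to $\cA\psi$. Then $\cA^*h$ is orthogonal to $\psi$, so $|Th|_2\le[\cA^*h]_\theta$ by assumption. Since $[\cA^*h]^2_\theta=\int h\cdot Th\,dx\le|h|_2|Th|_2$, we get $|Th|_2\le|h|_2$. Consequently,
\begin{equation}\label{eq:T}
\int h\cdot(h-Th)\,dx\ge\tfrac12|h-Th|_2^2\qquad\text{whenever }h\perp\cA\psi .
\end{equation}

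Let $a\in\cN$ satisfy $\Lambda a=0$, and put $v:=Wa$ and $h_i:=x_iW^{1/2}a$ for $i=1,\dots,N$. Since $a\in X$, we have $v\in Y_{N+2}$ and $h_i\in L^2$. The condition $\Lambda a=0$ says that $\int v\,dx=0$ and $h_i\perp\cA\psi$ for all $i$. Using $a=K_\theta*v$ and symmetrizing in $x$ and $y$, we obtain
\begin{align*}
\sum_{i=1}^N\int h_i\cdot(h_i-Th_i)\,dx
&=\iint\big(|x|^2-x\cdot y\big)\,v(x)\cdot K_\theta(x-y)v(y)\,dx\,dy\\
&=\frac12\iint|x-y|^2\,v(x)\cdot K_\theta(x-y)v(y)\,dx\,dy,
\end{align*}
where all integrals converge absolutely. By Proposition \ref{prop:identity} this is nonpositive. Hence \eqref{eq:T} gives $h_i=Th_i$ for all $i$, that is,
\[
W^{1/2}b_i=0,\qquad\text{where}\quad b_i:=x_i\,(K_\theta*v)-K_\theta*(x_iv)=(x_iK_\theta)*v .
\]
Thus every $b_i$ vanishes on the open set $\Omega:=\{W\ne0\}$. On the other hand, Euler's identity gives $\sum_i\partial_i(x_iK_\theta)=(N-1)K_\theta$, so $\sum_i\partial_ib_i=(N-1)a$. It follows that $a=0$ in $\Omega$. Therefore $Wa=0$ everywhere, and $a=\cK_\theta(Wa)=0$.
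\end{proof}

\begin{Rem}
For $m=1$ and $\theta=0$, $K_0$ is the Oseen tensor, and \eqref{eq:identity} reflects the formula
\[
|x|^2K_0(x)=\frac1{8\pi}\Big(|x|I+\frac{x\otimes x}{|x|}\Big)=\frac1{24\pi}D^2|x|^3 .
\]
The coefficient of $|P\widehat v|^2$ vanishes in this case, which is why the discussion of equality in the last proof is needed.
\end{Rem}

\section{Ground states of \eqref{eq:zero}}\label{sec:main}

For $\theta\in[0,2]$ we consider
\begin{equation}\label{eq:main}
\UU=\cK_\theta f(\UU),\qquad\UU\in\cH_\theta\setminus\{0\}.
\end{equation}
This is the weak form of $(-\Delta)^m\UU-(\frac1\theta-1)(-\Delta)^{m-1}\nabla\div\UU=f(\UU)$ if $\theta>0$, and of $(-\Delta)^m\UU+\nabla\Pi=f(\UU)$, $\div\UU=0$ if $\theta=0$. We assume the following.
\begin{itemize}
\item[(F1)] $f=\nabla F$ with $F\in\cC^2(\R^N)$ radial, and $|f'(\zeta)|\lesssim|\zeta|^{q-2}$ for $\zeta\in\R^N$.
\item[(F2)] $f'(\zeta)$ is positive definite for every $\zeta\ne0$.
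\end{itemize}
Examples are $f(\zeta)=|\zeta|^{q-2}\zeta/(1+|\zeta|^2)$ and the critical power
\begin{equation}\label{eq:power}
f(\zeta)=|\zeta|^{q-2}\zeta .
\end{equation}
To a solution $\UU$ we associate $W:=f'(\UU)$ and the corresponding $L$ and $\cN$. The \emph{Morse index} of $\UU$ is that of $L$. The generators of \eqref{eq:action} are the operators
\begin{equation}\label{eq:Z}
Z\UU:=A\UU-\big((Ax+y+\sigma x)\cdot\nabla\big)\UU-\frac\sigma2\UU,\qquad A=-A^T,\quad y\in\R^N,\quad\sigma\in\R,
\end{equation}
and we denote the space of all of them by $\mathfrak g$.

\begin{Th}\label{th:main}
Let $m\ge1$, $N=2m+1$, $\theta\in[0,2]$, and let $f$ be given by \eqref{eq:power}. There exists $\Phi_\theta\in\cH_\theta\cap X$ with the following properties.
\begin{enumerate}
\item[(a)] The solutions to \eqref{eq:main} of Morse index one are exactly the fields $g\Phi_\theta$, $g\in\cG$.
\item[(b)] Equality holds in $[\UU]_\theta^2\ge S_\theta|\UU|_q^2$, $\UU\in\cH_\theta$, if and only if $\UU=\alpha\,g\Phi_\theta$ with $\alpha\ge0$ and $g\in\cG$.
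\item[(c)] For every $R\in\cO(N)$ and $\eps\in\{1,-1\}$ with $Re_N=\eps e_N$,
\begin{equation}\label{eq:sym}
\Phi_\theta(Rx)=\eps R\,\Phi_\theta(x).
\end{equation}
For $N=3$ this means that $\Phi_\theta$ has the form \eqref{eq:pol}.
\item[(d)] $\Phi_\theta$ is nondegenerate: $\cN=\{Z\Phi_\theta:Z\in\mathfrak g\}$, and $\dim\cN=2N$.
\item[(e)] There is $c>0$ such that, for all $\UU\in\cH_\theta$,
\[
[\UU]_\theta^2-S_\theta|\UU|_q^2\ge c\inf_{\alpha\in\R,\ g\in\cG}[\UU-\alpha\,g\Phi_\theta]_\theta^2 .
\]
\end{enumerate}
\end{Th}

Part (e) is the analogue of the Bianchi--Egnell inequality \cite{BE}. The existence of an axis of symmetry does not depend on scale invariance.

\begin{Th}\label{th:general}
Let $m\ge1$, $N=2m+1$, $\theta\in[0,2]$, and assume (F1)--(F2). Let $\UU$ be a solution to \eqref{eq:main} of Morse index at most one. Then, after a translation and a rotation, $\UU(Rx)=R\,\UU(x)$ for every rotation $R$ that fixes $e_N$.
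\end{Th}

Theorem \ref{th:general} applies in particular to every nonzero local minimizer of $[\UU]_\theta^2$ under the constraint $\int F(\UU)\,dx=\mathrm{const}$, where $F(0)=0$. Indeed, such a field solves \eqref{eq:main} with a positive multiple of $f$, and $L\ge0$ on the tangent hyperplane of the constraint.

\section{The proof}\label{sec:proof}

Observe first that, under (F1)--(F2), every solution $\UU$ to \eqref{eq:main} lies in $X$. Indeed, Lemma \ref{lem:decay}(a) with $w=|\UU|$ and $V=C|\UU|^{q-2}$ gives $\UU\in L^r$ for all $r\in(N,\infty)$. Since $q-2\ge N+1$, this yields $V\in L^1\cap L^2$. Hence $\UU\in Y_1$ by Lemma \ref{lem:decay}(b), and $\UU\in X$ by Lemma \ref{lem:kernels}. In particular, $W=f'(\UU)$ satisfies \eqref{eq:W}.

Each $Z\in\mathfrak g$ is bounded from $X$ to $Y_1$. If $(g_\tau)$ is the one-parameter group generated by $Z$ and $\UU\in X$, then $|\partial_\tau g_\tau\UU|\lesssim\jx^{-1}$ for $|\tau|\le1$. This justifies all the differentiations under the integral sign below. For instance, if $\UU$ is a solution, then $Z\UU\in\cN$ whenever $\sigma=0$, and for all $Z\in\mathfrak g$ in the case \eqref{eq:power}.

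For $\UU\in X$ we introduce the moments
\[
\mm(\UU)=\big(\mm_1(\UU),\mm_2(\UU)\big):=\Big(\int f(\UU)\,dx,\ \int x|\UU|^q\,dx\Big).
\]
\emph{Until the end of the proof of Theorem \ref{th:main}, $f$ is given by \eqref{eq:power}.} Then $f\colon X\to Y_{N+1}$ and $\mm\colon X\to\R^{2N}$ are continuous polynomial maps, and
\[
\mm'(\UU)a=\Big(\int f'(\UU)a\,dx,\ q\int x\,\big(f(\UU)\cdot a\big)\,dx\Big),
\]
which makes sense for all $a\in Y_1$. For $g$ as in \eqref{eq:action} and $Z$ as in \eqref{eq:Z},
\begin{align}
\label{eq:mg}
\mm(g\UU)&=\big(t^{1/2}R\,\mm_1(\UU),\ tR\,\mm_2(\UU)+|\UU|_q^q\,y\big),\\
\label{eq:mZ}
\mm'(\UU)Z\UU&=\big((A+\tfrac\sigma2)\mm_1(\UU),\ (A+\sigma)\mm_2(\UU)+|\UU|_q^q\,y\big).
\end{align}
If $\UU$ is a solution, then $[\UU]_\theta^2=|\UU|_q^q$ and $\cK_\theta(W\UU)=(q-1)\UU$. So $\UU$ has Morse index one if and only if $L\ge0$ on the orthogonal complement of $\UU$, or equivalently
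\begin{equation}\label{eq:index}
L(a)+\frac{q-2}{|\UU|_q^q}\Big(\int f(\UU)\cdot a\,dx\Big)^2\ge0\qquad\text{for all }a\in\cH_\theta .
\end{equation}

\begin{Lem}\label{lem:nondeg}
Let $\UU$ be a solution of Morse index one. Then $\mm_1(\UU)\ne0$, the map $\mm'(\UU)\colon\cN\to\R^{2N}$ is bijective, and $\cN=\{Z\UU:Z\in\mathfrak g\}$.
\end{Lem}

\begin{proof}
Since $\UU\cdot Wa=(q-1)f(\UU)\cdot a$, Proposition \ref{prop:kernel} with $\psi=\UU$ shows that $\mm'(\UU)$ is injective on $\cN$.

Suppose that $\mm_1(\UU)=0$. After a translation, also $\mm_2(\UU)=0$. Then \eqref{eq:mZ} with $A=0$, $y=0$, $\sigma=1$ and the injectivity give $(x\cdot\nabla)\UU+\frac12\UU=0$. So $\UU$ is homogeneous of degree $-1/2$, which is impossible for a bounded nonzero field.

Hence $\mm_1(\UU)\ne0$, and \eqref{eq:mZ} shows that $\mm'(\UU)$ maps the subspace $\{Z\UU:Z\in\mathfrak g\}$ of $\cN$ onto $\R^{2N}$. The remaining claims follow.
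\end{proof}

Let $\Sigma$ be the set of all $(\theta,\UU)\in[0,2]\times X$ such that $\UU$ is a solution to \eqref{eq:main} of Morse index one and $\mm(\UU)=(e_N,0)$. By Lemma \ref{lem:nondeg} and \eqref{eq:mg}, every solution of index one can be brought to this normalization by an element of $\cG$.

\begin{Lem}\label{lem:local}
Near each of its points $(\theta_0,\UU_0)$, the set $\Sigma$ is the graph of a $\cC^1$-map from a neighbourhood of $\theta_0$ in $[0,2]$ to $X$.
\end{Lem}

\begin{proof}
Let $W_0$ and $\cN_0$ correspond to $(\theta_0,\UU_0)$. Define $\Psi\colon\R\times X\times\cN_0\to X\times\R^{2N}$ by
\[
\Psi(\theta,\UU,b):=\Big(\UU-\cK_\theta\big(f(\UU)+W_0b\big),\ \mm(\UU)-(e_N,0)\Big).
\]
Its derivative with respect to $(\UU,b)$ at $(\theta_0,\UU_0,0)$ is
\[
(a,b)\mapsto\big(a-\cK_{\theta_0}(W_0a)-b,\ \mm'(\UU_0)a\big).
\]
The map $X\ni a\mapsto W_0a\in Y_{N+1}$ is compact by the Arzel\`a--Ascoli theorem, and $\dim\cN_0=2N$. So the derivative is Fredholm of index zero. If $(a,b)$ is in its kernel, then
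\[
[b]_{\theta_0}^2=\int W_0b\cdot b\,dx=\int W_0a\cdot\big(b-\cK_{\theta_0}(W_0b)\big)\,dx=0.
\]
Thus $b=0$ and $a\in\cN_0$, whence $a=0$ by Lemma \ref{lem:nondeg}. By the implicit function theorem, the zeros of $\Psi$ near $(\theta_0,\UU_0,0)$ form a $\cC^1$-curve $\theta\mapsto(\UU(\theta),b(\theta))$. It remains to show that $b(\theta)=0$ and that $\UU(\theta)$ has index one, for $\theta\in[0,2]$ close to $\theta_0$.

Write $\UU=\UU(\theta)$, $b=b(\theta)$, and $v:=f(\UU)+W_0b$, so that $\UU=\cK_\theta v$. Let $Z\in\mathfrak g$ generate $(g_\tau)$. The function $\tau\mapsto\int v\cdot g_\tau\UU\,dx=(\UU,g_\tau\UU)_\theta$ is maximal at $\tau=0$, and $|g_\tau\UU|_q$ is constant. Hence $\int v\cdot Z\UU\,dx=0$ and $\int f(\UU)\cdot Z\UU\,dx=0$, and so $\int W_0b\cdot Z\UU\,dx=0$. By Lemma \ref{lem:nondeg}, we can choose $Z$ with $Z\UU_0=b$ and $|Z|\lesssim[b]_{\theta_0}$. Then
\[
[b]_{\theta_0}^2=\int W_0b\cdot Z(\UU_0-\UU)\,dx\lesssim\|\UU-\UU_0\|_X\,[b]_{\theta_0}^2,
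\]
which forces $b=0$ for $\theta$ close to $\theta_0$.

The operator $T$ associated with $(\theta,\UU(\theta))$ is norm continuous in $\theta$, because $f'(\UU(\theta))^{1/2}$ is continuous in $L^{2s}$. At $\theta_0$ it has exactly $2N+1$ eigenvalues in $[1,\infty)$, so nearby it has at most $2N+1$. One of them is $q-1$, and by \eqref{eq:mZ} the eigenvalue $1$ has multiplicity at least $2N$. Thus $\UU(\theta)$ has index one.
\end{proof}

\begin{Lem}\label{lem:compact}
If $(\theta_n,\UU_n)\in\Sigma$ and $|\UU_n|_q$ is bounded, then a subsequence converges in $[0,2]\times X$ to a point of $\Sigma$.
\end{Lem}

\begin{proof}
We have $|\UU_n|_q^q=[\UU_n]^2_{\theta_n}\ge\frac12|\nabla^m\UU_n|_2^2\ge\frac12S_1|\UU_n|_q^2$. So we may assume that $\theta_n\to\theta$, that $|\UU_n|_q^q\to\ell>0$, and, by \eqref{eq:gerard}, that $\VV_n:=g_n\UU_n\weakto\UU\ne0$ in $\cD^{m,2}$ and a.e. Then $f(\VV_n)\weakto f(\UU)$ in $L^{q'}$ and $f'(\VV_n)\weakto f'(\UU)$ in $L^s$. In particular, $\UU=\cK_\theta f(\UU)$.

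Fix $v\in L^{q'}$ and let $a_n:=\cK_{\theta_n}v$ and $a:=\cK_\theta v$. Then $a_n\to a$ in $L^q$, and $[a_n]_{\theta_n}\to[a]_\theta$ by \eqref{eq:riesz}. Passing to the limit in \eqref{eq:index} for $\VV_n$ and $a_n$, we obtain
\begin{equation}\label{eq:limindex}
L(a)+\frac{q-2}{\ell}\Big(\int f(\UU)\cdot a\,dx\Big)^2\ge0,
\end{equation}
where $L$ corresponds to $\UU$. By density, this holds for all $a\in\cH_\theta$. Since $L(\UU)=-(q-2)|\UU|_q^q$, the choice $a=\UU$ gives $|\UU|_q^q\ge\ell$. Hence $\VV_n\to\UU$ in $L^q$, and \eqref{eq:limindex} says that $\UU$ has index one.

The set $\{|\VV_n|^{q-2}\}$ is now relatively compact in $L^s$. As at the beginning of this section, Lemmas \ref{lem:decay} and \ref{lem:kernels} show that $(\VV_n)$ is bounded in $X$. Thus $\VV_n\to\UU$ locally uniformly, $f(\VV_n)\to f(\UU)$ in $Y_{N+1}$, and finally $\VV_n\to\UU$ in $X$.

If $t_n$ and $y_n$ are the parameters of $g_n$, then by \eqref{eq:mg}
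\[
\big(t_n^{1/2}e_N,\ |\UU_n|_q^q\,y_n\big)=\mm(\VV_n)\to\mm(\UU).
\]
Since $\mm_1(\UU)\ne0$ by Lemma \ref{lem:nondeg}, $g_n$ converges to some $g\in\cG$. So $\UU_n\to g^{-1}\UU$ in $L^q$, and in $X$ by the preceding paragraph.
\end{proof}

\begin{Lem}\label{lem:one}
There is at most one $\UU$ with $(1,\UU)\in\Sigma$.
\end{Lem}

\begin{proof}
We have $K_1=c|x|^{-1}I$ with $c>0$, so the equation is also invariant under rotations of the values alone. Let $A=-A^T$ and $Ae_N=0$. Then $A\UU\in\cN$ and $\mm'(\UU)A\UU=(Ae_N,0)=0$, so $A\UU=0$ by Lemma \ref{lem:nondeg}. As $N\ge3$, this gives $\UU=ue_N$, where $u=c|x|^{-1}*(|u|^{q-2}u)$.

Let $w:=c|x|^{-1}*|u|^{q-1}$. The field $we_1$ is orthogonal to $\UU$, hence
\[
0\le L(we_1)=\int|u|^{q-2}w\,(|u|-w)\,dx .
\]
If $u$ changed sign, we would have $w>|u|$ everywhere, a contradiction. Since $\mm_1(\UU)=e_N$, it follows that $u>0$. By \cite{CLO,Li}, every positive solution $u\in L^q$ to $u=c|x|^{-1}*u^{q-1}$ has the form $\gamma\,t^{1/2}(t^2+|x-y|^2)^{-1/2}$, where $t>0$, $y\in\R^N$, and $\gamma$ depends only on $N$. The condition $\mm(\UU)=(e_N,0)$ determines $t$ and $y$.
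\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{lem:exist}, $S_\theta$ is attained. A positive multiple $\UU$ of any minimizer solves \eqref{eq:main}, and Taylor's formula gives
\begin{equation}\label{eq:taylor}
[\UU+a]_\theta^2-S_\theta|\UU+a|_q^2=L(a)+O([a]_\theta^3)\qquad\text{as }a\to0\text{ with }(\UU,a)_\theta=0 .
\end{equation}
So $\UU$ has index one, and $\Sigma$ has at least one point over every $\theta\in[0,2]$. We show that it has only one.

Call a \emph{branch} a continuous map $\theta\mapsto\UU(\theta)\in X$, defined on an interval, whose graph lies in $\Sigma$. By Lemma \ref{lem:local}, branches are of class $\cC^1$, and two branches that agree at one point agree on their common domain. Along a branch, put $e(\theta):=|\UU(\theta)|_q^q$. We differentiate \eqref{eq:main} in $\theta$ and multiply by $f(\UU)$. Using $\cK_\theta f(\UU)=\UU$ and $W\UU=(q-1)f(\UU)$, we get
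\[
\int f(\UU)\cdot\partial_\theta\UU\,dx=D+(q-1)\int f(\UU)\cdot\partial_\theta\UU\,dx,\qquad D:=\int f(\UU)\cdot(\cK_1-\cK_0)f(\UU)\,dx .
\]
Thus $e'=-sD$. Both $\cK_0$ and $\cK_1-\cK_0$ are nonnegative, so $D\ge0$ and $\theta D\le e$. Therefore $e$ is nonincreasing and $\theta^se$ is nondecreasing. In particular, $e$ stays bounded when $\theta$ moves towards $1$ from either side.

Now take $(\theta_0,\UU_0)\in\Sigma$ and continue it towards $\theta=1$ as a branch on a maximal interval. By the bound on $e$ and Lemma \ref{lem:compact}, the branch accumulates at a point of $\Sigma$ over the end of this interval. By Lemma \ref{lem:local}, it coincides with the local branch through that point. Hence the branch reaches $\theta=1$. By Lemma \ref{lem:one}, any two such branches meet at $\theta=1$, so they coincide. Thus $\Sigma$ has exactly one point $(\theta,\Phi_\theta)$ over each $\theta$.

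This proves (a) and (b), and (d) is contained in Lemma \ref{lem:nondeg}. If $Re_N=\eps e_N$, then $\eps R\,\Phi_\theta(R^{-1}\cdot)$ is a solution of index one with moments $(e_N,0)$. It equals $\Phi_\theta$, which is (c).

For (e) we follow \cite{BE}. Let $d(\UU)^2$ be the infimum in (e). If (e) fails, there are $\UU_n$ with $[\UU_n]_\theta=1$ and $0<d(\UU_n)\le1$ such that $[\UU_n]_\theta^2-S_\theta|\UU_n|_q^2=o(d(\UU_n)^2)$. By Lemma \ref{lem:exist} and (b), $d(\UU_n)\to0$. For large $n$ the infimum is attained, since $g\Phi_\theta\weakto0$ when $g$ leaves every compact subset of $\cG$. After multiplying by constants and applying elements of $\cG$, we may therefore assume that $\UU_n=\Phi_\theta+a_n$ with $[a_n]_\theta=d(\UU_n)\to0$. By minimality and (d), $a_n$ is orthogonal to $\Phi_\theta$ and to $\cN$. Since $\cK_\theta W$ is compact, $L(a_n)\ge c[a_n]_\theta^2$ with $c>0$. In view of \eqref{eq:taylor}, this is a contradiction.
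\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
Translate so that $\mm_2(\UU)=0$, and put $\zeta:=\mm_1(\UU)$. Let $\mathfrak e\subset\mathfrak g$ consist of the generators with $\sigma=0$, so that $\dim\mathfrak e=N(N+1)/2$. For $Z\in\mathfrak e$ we have $Z\UU\in\cN$, and \eqref{eq:mZ} remains valid.

The largest eigenvalue of $\cK_\theta W$ is at least $1$, because $0\ne\partial_1\UU\in\cN$. Let $\psi$ be a corresponding eigenfunction. As the index is at most one, $L\ge0$ on the orthogonal complement of $\psi$. By Proposition \ref{prop:kernel}, the linear map $\mathfrak e\ni Z\mapsto\Lambda(Z\UU)$ has kernel
\[
\mathfrak h:=\{Z\in\mathfrak e:Z\UU=0\}.
\]
The first component of $\Lambda(Z\UU)$ is $A\zeta$, which is orthogonal to $\zeta$. So the rank of this map is at most $2N-1$ if $\zeta\ne0$, and at most $N$ if $\zeta=0$. Accordingly,
\[
\dim\mathfrak h\ge\tfrac12(N-1)(N-2)\ \text{ if }\zeta\ne0,\qquad\dim\mathfrak h\ge\tfrac12N(N-1)\ \text{ if }\zeta=0 .
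\]
On the other hand, by \eqref{eq:mZ}, $\mathfrak h$ is contained in $\{Z\in\mathfrak e:y=0,\ A\zeta=0\}$, whose dimension equals the respective lower bound. So the two spaces coincide, and $\UU$ is equivariant under all rotations that fix $\zeta$.
\end{proof}

\begin{Rem}\label{rem:pressure}
An integrable divergence-free field has mean zero, whereas $\int f(\Phi_0)\,dx=e_N$. Hence $\nabla\Pi\ne0$ for $\Phi_0$. Moreover, $\widehat\Phi_0=|\xi|^{-2m}P\big(e_N+o(1)\big)$ as $\xi\to0$, and $4m>N$, so $\Phi_0\notin L^2$.
\end{Rem}

\section{The normalized curl-curl problem}\label{sec:norm}

Let $\rho>0$, $2+\frac{4m}N<p<q$, and $f_p(\zeta):=|\zeta|^{p-2}\zeta$. We study
\begin{equation}\label{eq:normm}
(-\Delta)^m\UU+\lambda\UU+\nabla\Pi=f_p(\UU),\qquad\div\UU=0,\qquad|\UU|_2^2=\rho,
\end{equation}
which is \eqref{eq:norm} for $m=1$. Put $\delta:=\frac Nm(\frac12-\frac1p)\in(0,1)$, so that $\delta p=(p-2)s>2$. On the space $\cV:=\cH_0\cap L^2$ we define
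\begin{gather*}
E(\UU):=\frac12[\UU]_0^2-\frac1p|\UU|_p^p,\\
\cS:=\{\UU\in\cV:|\UU|_2^2=\rho\},\qquad
\cQ_p:=\{\UU\in\cV\setminus\{0\}:[\UU]_0^2=\delta|\UU|_p^p\}.
\end{gather*}
These are the energy and the constraints of \cite[Section 5]{BMS}, with all divergence-free fields in place of the azimuthal ones. A \emph{normalized ground state} is a minimizer of $E$ on $\cS\cap\cQ_p$.

Consider also the quotients
\[
\cR_p(\UU):=\frac{[\UU]_0^{2\delta}\,|\UU|_2^{2(1-\delta)}}{|\UU|_p^2},\qquad
\cI_p(\UU):=\frac{[\UU]_0^2+|\UU|_2^2}{|\UU|_p^2},
\]
and let $\gamma_p:=\inf_{\cV\setminus\{0\}}\cR_p$. Elementary scaling gives the following facts. The quotient $\cR_p$ is constant on each family $\{\alpha\UU(t\,\cdot):\alpha,t>0\}$, and exactly one member of the family lies in $\cS\cap\cQ_p$. Next,
\begin{equation}\label{eq:RI}
\min_{t>0}\cI_p\big(\UU(t\,\cdot)\big)=\delta^{-\delta}(1-\delta)^{\delta-1}\cR_p(\UU).
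\end{equation}
Finally, on $\cS\cap\cQ_p$,
\[
E(\UU)=\Big(\frac12-\frac1{\delta p}\Big)[\UU]_0^2,\qquad[\UU]_0^{\delta p-2}=\delta^{-1}\rho^{-(1-\delta)p/2}\,\cR_p(\UU)^{p/2}.
\]
So the normalized ground states are exactly the minimizers of $\cR_p$ that lie in $\cS\cap\cQ_p$. Every minimizer of $\cR_p$ satisfies
\begin{equation}\label{eq:EL}
(-\Delta)^m\UU+\lambda\UU+\nabla\Pi=\beta f_p(\UU),\qquad
\lambda=\frac{1-\delta}{\delta}\frac{[\UU]_0^2}{|\UU|_2^2},\qquad\beta=\frac{[\UU]_0^2}{\delta|\UU|_p^p},
\end{equation}
and $\beta=1$ on $\cQ_p$.

Let $p_n\to q^-$. We call a sequence of minimizers $\UU_n\in\cQ_{p_n}$ of $\cR_{p_n}$ \emph{adapted} if it is bounded in $Y_1$, converges to $\Phi_0$ in $\cH_0$, and satisfies
\begin{equation}\label{eq:adapted}
\int f_{p_n}(\UU_n)\,dx\in\R e_N,\qquad\int x|\UU_n|^{p_n}\,dx=0 .
\end{equation}
We always assume that $p_n-2\ge N+\frac12$, and we write $\delta_n$, $\lambda_n$, $\beta_n$ for the corresponding constants.

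\begin{Lem}\label{lem:adapted}
Let $p_n\to q^-$ and let $\UU_n$ minimize $\cR_{p_n}$. Then, along a subsequence, $(\alpha_ng_n\UU_n)$ is adapted for some $\alpha_n>0$ and $g_n\in\cG$.
\end{Lem}

\begin{proof}
Since $\cV$ is dense in $\cH_0$, we have $\limsup_n\gamma_{p_n}\le S_0$. By H\"older's inequality,
\[
\gamma_{p_n}=\cR_{p_n}(\UU_n)\ge\big([\UU_n]_0^2/|\UU_n|_q^2\big)^{\delta_n}\ge S_0^{\delta_n}.
\]
As $\delta_n\to1$, it follows that $\gamma_{p_n}\to S_0$ and that $(\UU_n)$ is a minimizing sequence for $S_0$. By Lemma \ref{lem:exist} and Theorem \ref{th:main}(b), we may assume that $\UU_n\to\Phi_0$ in $\cH_0$ and a.e.

Since $\Phi_0\notin L^2$, we have $|\UU_n|_2\to\infty$, hence $\lambda_n\to0$. Testing \eqref{eq:EL} with a divergence-free $\varphi\in\cC_0^\infty$ such that $(\Phi_0,\varphi)_0\ne0$, we see that $\beta_n\to1$. Multiplying $\UU_n$ by $\beta_n^{1/(p_n-2)}$, we may thus assume that $\UU_n\in\cQ_{p_n}$. Then
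\[
\UU_n=G_{\lambda_n}*f_{p_n}(\UU_n),\qquad|\UU_n|_{p_n}^{p_n}=[\UU_n]_0^2/\delta_n\to|\Phi_0|_q^q,
\]
and $\cR_{p_n}(\UU_n)\to S_0$ yields $|\UU_n|_2^{1-\delta_n}\to1$. With $\vartheta_n:=(1-\delta_n)p_n/(p_n-2)$, H\"older's inequality gives
\[
\int|\UU_n|^{(p_n-2)s}\,dx=\int|\UU_n|^{\delta_np_n}\,dx\le|\UU_n|_2^{2\vartheta_n}|\UU_n|_{p_n}^{p_n(1-\vartheta_n)}\to|\Phi_0|_q^q .
\]
Together with the a.e. convergence, this shows that $|\UU_n|^{p_n-2}\to|\Phi_0|^{q-2}$ in $L^s$.

By Lemmas \ref{lem:kernels} and \ref{lem:decay}(a), $(\UU_n)$ is bounded in $L^r$ for every $r\in(N,\infty)$. So $(|\UU_n|^{p_n-2})$ is bounded in $L^1\cap L^2$, and $(\UU_n)$ is bounded in $Y_1$ by Lemma \ref{lem:decay}(b). By dominated convergence, the two integrals in \eqref{eq:adapted} tend to $e_N$ and $0$. We achieve \eqref{eq:adapted} by rigid motions that tend to the identity.
\end{proof}

\begin{Lem}\label{lem:two}
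Let $(\UU_n)$ and $(\VV_n)$ be adapted sequences with the same exponents $p_n$. Then $\VV_n=t_n^{2m/(p_n-2)}\UU_n(t_n\cdot)$ for large $n$, where $t_n^{2m}$ is the ratio of the multipliers $\lambda$ of $\VV_n$ and $\UU_n$.
\end{Lem}

\begin{proof}
Suppose that $\lambda_n\to0^+$, that $v_n,v_n'\in Y_{N+1}$, and that $v_n\to v$ and $v_n'\to v'$ in $L^1$. By Plancherel's theorem, the substitution $\xi=\lambda_n^{1/2m}\eta$, and dominated convergence,
\begin{equation}\label{eq:L2}
\lambda_n^{1-\frac1{2m}}\int(G_{\lambda_n}*v_n)\cdot(G_{\lambda_n}*v_n')\,dx\to c_0\int v\,dx\cdot\int v'\,dx,
\end{equation}
where $c_0:=\frac{N-1}{N}(2\pi)^{-N}\int(|\eta|^{2m}+1)^{-2}d\eta\in(0,\infty)$.

For an adapted sequence, $\lambda_n\to0$ and $f_{p_n}(\UU_n)\to f_q(\Phi_0)$ in $L^1$. So \eqref{eq:L2} and the formula for $\lambda$ in \eqref{eq:EL} give
\[
\lambda_n^{1/2m}=\big(1+o(1)\big)(1-\delta_n)\,[\Phi_0]_0^2/c_0 .
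\]
The same holds for $(\VV_n)$, hence $t_n\to1$. The sequence $t_n^{2m/(p_n-2)}\UU_n(t_n\cdot)$ is then adapted and has the same multipliers as $(\VV_n)$. We may therefore assume that $t_n=1$, and we have to show that $\UU_n=\VV_n$ for large $n$. For a minimizer $\UU\in\cQ_p$ of $\cR_p$, the values of $\lambda$ and $\gamma_p$ determine $[\UU]_0$, $|\UU|_p$, and $|\UU|_2$. In particular,
\begin{equation}\label{eq:samemass}
|\UU_n|_2=|\VV_n|_2 .
\end{equation}

Suppose that $\UU_n\ne\VV_n$ along a subsequence, and put $a_n:=(\UU_n-\VV_n)/|\UU_n-\VV_n|_q$. Then
\[
a_n=G_{\lambda_n}*(W_na_n),\qquad W_n:=\int_0^1f_{p_n}'\big(\VV_n+\tau(\UU_n-\VV_n)\big)\,d\tau,\qquad|W_n|\lesssim\jx^{-N-1/2}.
\]
By Lemmas \ref{lem:decay} and \ref{lem:kernels}, $(a_n)$ is bounded in $X$. Along a further subsequence, $a_n\to a$ locally uniformly and in $L^q$, and $W_n\to W:=f_q'(\Phi_0)$ a.e. Hence $|a|_q=1$, $W_na_n\to Wa$ in $L^1$, and $a=K_0*(Wa)$, that is, $a\in\cN$.

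Subtracting the conditions \eqref{eq:adapted} for $\UU_n$ and $\VV_n$, dividing by $|\UU_n-\VV_n|_q$, and passing to the limit, we get
\[
\int Wa\,dx\in\R e_N,\qquad\int x\,\big(f_q(\Phi_0)\cdot a\big)\,dx=0 .
\]
By \eqref{eq:samemass}, $\int(\UU_n+\VV_n)\cdot a_n\,dx=0$, and so \eqref{eq:L2} gives $e_N\cdot\int Wa\,dx=0$. Thus $\mm'(\Phi_0)a=0$, and $a=0$ by Lemma \ref{lem:nondeg}, a contradiction.
\end{proof}

We can now prove the result on the normalized problem.

\begin{Th}\label{th:norm}
Let $m\ge1$, $N=2m+1$, $2+\frac{4m}{N}<p<q$, and $\rho>0$.
\begin{enumerate}
\item[(a)] Normalized ground states exist, and each of them solves \eqref{eq:normm} with some $\lambda>0$.
\item[(b)] If $m=1$, then the infimum of $E$ over the azimuthal fields \eqref{eq:azim} in $\cS\cap\cQ_p$ is strictly greater than $\inf_{\cS\cap\cQ_p}E$.
\item[(c)] There is $p_0<q$, depending only on $m$, such that for $p>p_0$ the normalized ground state is unique up to rigid motions, and satisfies \eqref{eq:sym} after a suitable rigid motion.
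\end{enumerate}
\end{Th}

\begin{proof}
(a) Take a minimizing sequence for $\cI_p$ on $\cV$ with $|\UU_n|_p=1$. By Lions' lemma in $H^m$ (see \cite[Lemma 2.2]{BMS}), suitable translates have a nonzero weak limit along a subsequence. The argument of Lemma \ref{lem:exist}, with $p$ in place of $q$, shows that the limit is a minimizer. By \eqref{eq:RI} it minimizes $\cR_p$, and the claim follows by scaling and \eqref{eq:EL}.

(b) By \eqref{eq:RI}, it suffices to compare the two infima of $\cI_p$. Let $\|\cdot\|$ be the $H^1$-norm, and let $\sigma_p:=\inf\|u\|^2/|u|_p^2$ over scalar functions $u\in H^1(\R^3)\setminus\{0\}$. It is classical that $\sigma_p$ is attained by a radial $w>0$ with $-\Delta w+w=w^{p-1}$. Define $\VV\in\cV$ by $\widehat\VV:=\widehat w\,Pe_3$. The spherical mean of $e_3\cdot Pe_3$ is $2/3$, so
\[
\|\VV\|^2=\tfrac23\|w\|^2,\qquad\int w^{p-1}\,\VV\cdot e_3\,dx=\tfrac23|w|_p^p .
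\]
By H\"older's inequality, $|\VV|_p\ge\frac23|w|_p$. Hence $\inf_\cV\cI_p\le\frac32\sigma_p$.

Now let $\UU=(U_1,U_2,0)\in\cV\setminus\{0\}$ be azimuthal, and put $\kappa_p:=\frac1{2\pi}\int_0^{2\pi}|\sin\tau|^p\,d\tau$. The function $U_1$ is odd in $x_2$, and $U_2$ is a rotated copy of $U_1$. So the positive part $U_1^+$ satisfies $\|U_1^+\|^2=\frac14\|\UU\|^2$ and $|U_1^+|_p^p=\frac12\kappa_p|\UU|_p^p$. Therefore
\[
\cI_p(\UU)\ge4(\kappa_p/2)^{2/p}\sigma_p\ge4(\kappa_{10/3}/2)^{3/5}\sigma_p .
\]
The second inequality holds because $(\kappa_p/2)^{1/p}$ is the $L^p$-norm of $(\sin\tau)^+$ with respect to a probability measure, and $p>10/3$. By H\"older's inequality,
\[
\kappa_{10/3}^3\ge\frac{\kappa_3^4}{\kappa_2}=\frac{512}{81\pi^4}>0.06>8\Big(\frac38\Big)^5 .
\]
Hence $4(\kappa_{10/3}/2)^{3/5}>\frac32$, which proves (b).

(c) Suppose that, for some $p_n\to q^-$, the quotient $\cR_{p_n}$ has two minimizers that are not related by a positive factor and an element of $\cG$. By Lemma \ref{lem:adapted} we may assume that both sequences are adapted, which contradicts Lemma \ref{lem:two}. So for $p$ close to $q$ the minimizer is unique up to these transformations. The constraint $\cS\cap\cQ_p$ fixes the factor and the dilation, and only rigid motions remain.

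If the symmetry failed for some $p_n\to q^-$, there would be an adapted sequence $(\UU_n)$ and $R_n\in\cO(N)$ with $R_ne_N=\eps_ne_N$ such that $\VV_n:=\eps_nR_n\UU_n(R_n^{-1}\cdot)\ne\UU_n$. By Theorem \ref{th:main}(c), $(\VV_n)$ is adapted, and it has the same multipliers as $(\UU_n)$. This again contradicts Lemma \ref{lem:two}.
\end{proof}

\end{document}
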